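\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbb{M}^n(\varepsilon)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\s}{\mathrm{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ar}{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}

\title[Singularities of the IMCF]{Singularities of the inverse mean curvature flow\\ in the sphere, in Euclidean space and in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

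\begin{document}

\begin{abstract}
We determine how a closed solution of the inverse mean curvature flow in $\Sp^n$, $\R^n$ or $\Hy^n$ can end, without assuming symmetry, convexity or embeddedness. For $3\le n\le7$ the second fundamental form stays bounded up to the singular time $T$, and this holds in any compact ambient manifold. The range is sharp: in each space form of dimension $n\ge8$ there is a solution whose curvature blows up. For $n\le7$ the flow converges to a $C^{1,1}$ hypersurface, whose mean curvature vanishes on a set of positive measure that is not strictly stable. Unless the whole limit is minimal, the singularity is not self-similar: along a sequence of times the speed is at least $c\sqrt{\log|\log(T-t)|/(T-t)}$. Finally, in every dimension $n\ge3$, an immersed solution that never becomes singular is eventually embedded and star-shaped.
\end{abstract}

\maketitle

\section{Introduction}

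Under the inverse mean curvature flow (IMCF), a mean-convex hypersurface expands with normal speed $1/H$. The classical theory treats special initial data. Closed star-shaped hypersurfaces flow for all time in $\R^n$ \cite{Ge1,Ur} and in $\Hy^n$ \cite{Ge2}, although in $\Hy^n$ they need not become round \cite{HW}. Strictly convex hypersurfaces of $\Sp^n$ converge to an equator \cite{Ge3,MS}. For other data, such as a thin torus in $\R^3$, the flow breaks down. The weak flow of Huisken and Ilmanen \cite{HI1} avoids the breakdown by jumping, but it does not describe it.

The usual candidates for models of singularities and of long-time behaviour are the self-similar solutions. For the IMCF in $\R^n$ they were studied by Drugan, Lee and Wheeler \cite{DLW}, among others. Recently dos Reis, Adriano and Furtado \cite{RAF} analysed the invariant solitons of $\Sp^n$ and $\Hy^n$, and showed that no soliton with respect to a Killing field is closed. The underlying question remains: what does a general closed solution look like at the end of its life?

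Little has been known. Smoczyk \cite{Sm}, for surfaces, and Huisken and Ilmanen \cite{HI2}, in all dimensions, proved that a solution in $\R^n$ stays smooth while $H$ is bounded away from zero. Their bound for the second fundamental form $A$ degenerates as $\min H\to0$. Harvie \cite{Ha2} proved that $A$ stays bounded for rotational tori in $\R^3$, and left the general case open. He also showed that an embedded non-spherical solution in $\R^n$ either becomes singular or intersects itself \cite{Ha1}. Heidusch \cite{He} obtained $C^{1,1}$ estimates for weak solutions. These use the minimising property of the level sets, which a classical solution may lose well before it becomes singular.

In this paper we treat arbitrary closed immersed solutions. The picture is as follows:
\begin{itemize}[nosep]
\item for $3\le n\le7$ the curvature never blows up in finite time (Theorem~\ref{thm:curv});
\item for every $n\ge8$ it can blow up, in each of the three space forms (Theorem~\ref{thm:eight});
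\item a singularity with bounded curvature is never concentrated on a null set: a part of positive measure of the hypersurface becomes minimal, and this part is not strictly stable (Theorem~\ref{thm:limit}(ii));
\item unless the whole hypersurface becomes minimal, the speed exceeds the self-similar rate $(T-t)^{-1/2}$, along a sequence of times, by a factor $\sqrt{\log|\log(T-t)|}$ (Theorem~\ref{thm:limit}(iii));
\item a solution without singularities is eventually a star-shaped sphere (Theorem~\ref{thm:immortal}).
\end{itemize}
Thus in $\R^n$ and $\Hy^n$, $3\le n\le7$, no singularity of a closed solution forms at the self-similar rate.

The curvature bound rests on one observation. Since $H$ is bounded above, a blow-up limit is minimal. To become curved at a small scale the hypersurface had to move, and it moves in one direction only. Its displacement converges to a positive Jacobi field, so the limit is stable, although the flow is not assumed to minimise anything. The Bernstein theorems of Schoen, Simon and Yau \cite{SSY} and of Bellettini \cite{Be} then apply. Producing Jacobi fields from one-sided approximations is a familiar device in minimal surface theory, see e.g.\ \cite{HS}. We also use the interior curvature estimate of Ecker and Huisken \cite{EH}, in a form close to \cite{He}.

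Theorems~\ref{thm:curv} and~\ref{thm:eight} may be compared with the extension problem for the mean curvature flow, solved for embedded surfaces by Li and Wang \cite{LW}. The counterexamples of Vel\'azquez \cite{Ve} and Stolarski \cite{St} to that problem are built, like ours, on the Hardt--Simon foliation. The speed of the IMCF solves an equation of the form $v_t=v^2(\Delta v+qv)$. For constant $q$ and a fixed flat metric, its blow-up was studied by Friedman and McLeod \cite{FM}, Angenent \cite{An} and Winkler \cite{Wi}. Angenent and Vel\'azquez \cite{AV} found the $\log\log$ rate for a class of one-dimensional solutions. We obtain that rate as a lower bound for all solutions by an integral argument.

Section~\ref{sec:main} states the results, and Section~\ref{sec:prelim} collects the evolution equations and a local estimate. The curvature bound is proved in Section~\ref{sec:curv}, and the limit and the rate are studied in Section~\ref{sec:limit}. Section~\ref{sec:eight} contains the examples in high dimensions, and Section~\ref{sec:immortal} treats solutions that exist for all time.

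\section{Main results}\label{sec:main}

\subsection{Setting}
Let $n\ge3$, let $M^n$ be a smooth Riemannian manifold, and let $\Sigma^{n-1}$ be closed and connected. A \emph{closed solution} of the IMCF is a smooth family of immersions $F:\Sigma\times[0,T)\to M$, with unit normal $\nu$, such that
\begin{equation}\label{eq:imcf}
\partial_tF=v\,\nu,\qquad v=\frac1H,\qquad H=\operatorname{div}_\Sigma\nu>0 .
\end{equation}
Here $H$ is the sum of the principal curvatures; using their average, as in \cite{RAF}, only rescales time. We write $\Sigma_t$ for the immersed hypersurface at time $t$. The solution is \emph{maximal} if it has no smooth extension beyond $T$. We put
\[
q=|A|^2+\overline{\mathrm{Ric}}(\nu,\nu).
\]
We denote by $\M$ the space $\Sp^n$, $\R^n$ or $\Hy^n$, for $\varepsilon=1,0,-1$ respectively.

\subsection{The curvature at a singular time}

\begin{theorem}[Bounded curvature]\label{thm:curv}
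Let $F$ be a closed solution in $M^n$, with $T<\infty$ and with relatively compact image. The last condition always holds in $\M$.
\begin{enumerate}[label=(\roman*)]
\item If $3\le n\le7$, then $\sup_{\Sigma\times[0,T)}|A|<\infty$.
\item In any dimension, if $|A|$ is unbounded, then suitable dilations of a sequence $\Sigma_{t_j}$ converge locally in $C^1$ to a complete, non-flat, two-sided stable minimal hypersurface of $\R^n$, which is properly immersed and has Euclidean volume growth.
\end{enumerate}
\end{theorem}

The restriction on $n$ in (i) cannot be relaxed.

\begin{theorem}[Curvature blow-up for $n\ge8$]\label{thm:eight}
Let $n\ge8$. In each $\M$ there are a point $o$ and a maximal closed solution with $T<\infty$, starting from an embedded $\Sp^4\times\Sp^{n-5}$, such that $\operatorname{dist}(o,\Sigma_t)\to0$ as $t\to T$ and
\[
\frac cr\le|A|\le\frac Cr,\qquad H\ge c\,r^{(n-3)/2}\qquad\text{on }\Sigma\times[0,T).
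\]
Here $r$ is the distance to $o$, and $c,C>0$ are constants.
\end{theorem}

\subsection{The limit hypersurface}
Let
\[
\V(t)=\int_t^T\!\!\int_{\Sigma_\sigma}v\,d\mu\,d\sigma
\]
be the volume, counted with multiplicity, that remains to be swept out after time $t$. The next result applies to every finite-time singularity when $n\le7$.

\begin{theorem}[Structure of the singularity]\label{thm:limit}
Let $F$ be a maximal closed solution in $\M$, with $T<\infty$ and with bounded second fundamental form.
\begin{enumerate}[label=(\roman*)]
\item We have $\V(0)<\infty$. As $t\to T$, the hypersurfaces $\Sigma_t$ converge as graphs, in $C^{1,\alpha}$ for every $\alpha<1$, to a closed immersed $C^{1,1}$ hypersurface $\Sigma_T$ with $H\ge0$.
\item The \emph{minimal part} $Z=\{H=0\}\subset\Sigma_T$ has positive measure and is not strictly stable: there is $\phi\in W^{1,2}(\Sigma_T)$, $\phi\ge0$, $\phi\not\equiv0$, which vanishes almost everywhere outside $Z$ and satisfies
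\[
\int_{\Sigma_T}\big(|\nabla\phi|^2-q\phi^2\big)\,d\mu\le0 .
\]
\item We have $\V(t)\ge c\sqrt{T-t}$ for some $c>0$. If $\Sigma_T$ is not a minimal hypersurface, then, with $\tau=T-t$,
\begin{equation}\label{eq:loglog}
\limsup_{t\to T}\frac{\V(t)}{\sqrt{\tau\log|\log\tau|}}>0,\qquad
\limsup_{t\to T}\ \sqrt{\frac{\tau}{\log|\log\tau|}}\ \max_{\Sigma_t}\frac1H>0 .
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Solutions without singularities}

\begin{theorem}[Long-time behaviour]\label{thm:immortal}
Let $n\ge3$, and let $F$ be a closed solution in $\M$ with $T=\infty$. Then $\varepsilon\le0$, and $\Sigma_t$ is embedded and strictly star-shaped for all large $t$.
\end{theorem}

From then on the asymptotic results of \cite{Ge1,Ur,Ge2} apply. Since $\R^n$ and $\Hy^n$ contain no closed minimal hypersurface, Theorems~\ref{thm:curv}, \ref{thm:limit} and~\ref{thm:immortal} combine as follows.

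\begin{corollary}\label{cor:tri}
Let $3\le n\le7$. Every maximal closed solution in $\M$ is of exactly one of the following types:
\begin{enumerate}[label=(\Alph*)]
\item $\varepsilon\le0$, $T=\infty$, and $\Sigma_t$ is eventually an embedded star-shaped sphere;
\item $\varepsilon=1$, $T<\infty$, and $\Sigma_t$ converges with bounded curvature to a closed minimal hypersurface;
\item $T<\infty$, and $\Sigma_t$ converges with bounded curvature to a $C^{1,1}$ hypersurface with $0<|Z|<|\Sigma_T|$, at a rate that satisfies \eqref{eq:loglog}.
\end{enumerate}
In $\R^n$ and $\Hy^n$, every solution that is not diffeomorphic to a sphere is of type (C).
\end{corollary}

\begin{remark}
Geodesic spheres give examples of types (A) and (B). We do not prove that $Z$ has interior points, nor that the lower bound \eqref{eq:loglog} is attained by a hypersurface.
\end{remark}

\section{Preliminaries and general properties}\label{sec:prelim}

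Let $\LL=\partial_t-v^2\Delta$. The standard evolution equations \cite{HP} give
\begin{equation}\label{eq:evol}
\partial_t\,d\mu=d\mu,\qquad \partial_tH=-\Delta v-qv,\qquad \LL v=qv^3 .
\end{equation}
Suppose that $\overline{\mathrm{Ric}}\ge-C$ along the flow. Since $|A|^2v^2\ge\frac1{n-1}$, we have $\LL v\ge\frac v{n-1}-Cv^3$, and the maximum principle gives
\begin{equation}\label{eq:Lambda}
H\le\Lambda:=\max\big\{\max\nolimits_{\Sigma_0}H,\ \sqrt{(n-1)C}\big\}.
\end{equation}
In particular $v\le\Lambda v^2$, which we use to absorb terms of order $v$.

In $\R^n$ and $\Hy^n$, let $r$ be the distance to a point, and let $\s(r)=r$ or $\sinh r$, respectively. At a maximum of $r$ on $\Sigma_t$ the normal is $\partial_r$, because $H>0$, and $H\ge(n-1)\s'/\s$. Hence, with $R=\max_{\Sigma_0}r$,
\begin{equation}\label{eq:ball}
\s(r)\le e^{t/(n-1)}\,\s(R)\qquad\text{on }\Sigma_t .
\end{equation}
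So in $\M$ the image of a solution with $T<\infty$ is relatively compact.

If both $|A|$ and $v$ are bounded on a finite interval $[0,T)$, then the local graphs of $\Sigma_t$ solve a uniformly parabolic equation, convex in the second derivatives, with bounded $C^2$ norm. By Krylov's estimates the solution extends beyond $T$, as in \cite{HI2}. Thus
\begin{equation}\label{eq:cont}
\text{on a maximal solution with $T<\infty$ and bounded $|A|$, the speed $v$ is unbounded.}
\end{equation}

We need three more formulas. For a function $\Psi$ on $M$,
\begin{equation}\label{eq:amb}
\LL\Psi=v^2\big(2H\,\partial_\nu\Psi-\tr_\Sigma\overline\nabla^2\Psi\big).
\end{equation}
Let $Y$ be a vector field on $M$ and $\omega=\la Y,\nu\ra$. From $\partial_t\nu=v^2\nabla H$ and $\Delta\omega=\la Y,\nabla H\ra-|A|^2\omega+O(1+|A|)$ we get
\begin{equation}\label{eq:omega}
\LL\omega=v^2\big(|A|^2\omega+O(1+|A|)\big),\qquad |\nabla\omega|\le C(1+|A|).
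\end{equation}
Finally, by Simons' identity the shape operator satisfies
\[
\LL A=v^2\big(|A|^2A-2HA^2+O(1+|A|)\big)-2v^3\,\nabla H\otimes\nabla H .
\]
Let $\kappa$ be the largest principal curvature. Since $H>0$, we have $0<\kappa\le|A|\le C(n)\kappa$, and, in the barrier sense,
\begin{equation}\label{eq:kappa}
\LL\kappa\le v^2\big(|A|^2\kappa+C(1+\kappa)\big).
\end{equation}

The following estimate does not involve a lower bound for $H$. We write $D_\rho$ for the ball of radius $\rho$ in $\R^{n-1}$.

\begin{lemma}\label{lem:EH}
Suppose that, in a chart $(x,y)$ of $M$, the graphs $y=h(x,t)$, $x\in D_{1/2}$, $t\in[t_0,t_1]$, move by the IMCF, with $H\le\Lambda$ and $\frac23\le\la\partial_y,\nu\ra\le\frac43$. Let $0\le\zeta\le1$ be a smooth function with compact support in $D_{1/2}\times\R$. Then
\[
\zeta|A|\le C\big(1+\max\nolimits_{t=t_0}\zeta|A|\big),
\]
where $C$ depends only on $n$, $\Lambda$, $\|\zeta\|_{C^2}$ and bounds for the metric in the chart.
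\end{lemma}

\begin{proof}
Let $\omega=\la\partial_y,\nu\ra$ and $\phi=\omega-\frac12$, so that $\phi\ge\frac16$ and $\omega/\phi\ge\frac32$. Suppose that $\zeta\kappa/\phi$ attains its maximum at a time $t>t_0$, at a point where $\zeta\kappa\ge1$. By \eqref{eq:amb}--\eqref{eq:kappa}, at this point
\[
0\le v^{-2}\LL\log\frac{\zeta\kappa}\phi\le-\frac12|A|^2+C|A|+\frac C{\zeta^2}+|\nabla\log\kappa|^2-|\nabla\log\phi|^2 .
\]
There $\nabla\log\kappa=\nabla\log\phi-\nabla\log\zeta$, so the last two terms add up to at most $C|A|/\zeta+C/\zeta^2$. Hence $\zeta|A|\le C$ at the maximum.
\end{proof}

\section{The curvature bound}\label{sec:curv}

\subsection{Displacement}
We call \emph{adapted coordinates} at $(p,t)$ the normal coordinates $(x,y)\in\R^{n-1}\times\R$ of $M$ centred at $F(p,t)$ in which $\nu(p,t)=\partial_y$. Fix $\varrho_0>0$ smaller than the injectivity radius along the flow; it is rescaled together with the metric. As in \cite{La}, the \emph{graph radius} $\varrho(p,t)$ is the supremum of the $\rho\le\varrho_0/2$ for which $F(\cdot,t)$ maps a neighbourhood of $p$ diffeomorphically onto a graph over $D_\rho$ with gradient at most $\frac1{10}$, in adapted coordinates.

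The IMCF is invariant under multiplication of the metric by a constant, with no change of time. We say that the flow is \emph{normalised} on a time interval if there $\varrho\ge1$, $H\le1$, and the metric is $10^{-3}$-close in $C^4$ to the Euclidean one on the ball of radius $10$ in all adapted coordinates.

In a chart, the area of a graph is $\int\mathcal F(x,h,Dh)\,dx$, where $\mathcal F$ is smooth and strictly convex in $Dh$. With $\bar g$ the ambient metric,
\begin{equation}\label{eq:graph}
-\operatorname{div}\mathcal F_{Dh}(x,h,Dh)+\mathcal F_h(x,h,Dh)=H\sqrt{\det\bar g}.
\end{equation}
For a normalised flow, the De Giorgi--Nash and $W^{2,p}$ estimates \cite[Chapters~8, 9, 13]{GT} therefore give uniform interior $C^{1,1/2}$ bounds for the unit graphs.

Given times $s\le t$, let
\[
\ell(p)=\ell(p;s,t)=\int_s^tv(p,\sigma)\,d\sigma
\]
be the length of the trajectory of $p$. The next lemma is a Harnack inequality for $\ell$. It does not depend on the length of $[s,t]$.

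\begin{lemma}\label{lem:disp}
There are $\delta\in(0,\frac1{10})$ and $C$, depending only on $n$, with the following property. Suppose that the flow is normalised on $[s,t]$, that $H\le\Lambda\le1$ there, and that $\ell(p)\le\delta$. Take adapted coordinates at $(p,t)$.
\begin{enumerate}[label=(\roman*)]
\item For $\sigma\in[s,t]$, a neighbourhood of $p$ in $\Sigma_\sigma$ is the graph of a function $h(\cdot,\sigma)$ on $D_{1/2}$, with
\[
\partial_\sigma h>0,\qquad |Dh|\le\tfrac14,\qquad \|h(\cdot,\sigma)\|_{C^{1,1/2}}\le C .
\]
The angle between $\nu(p,\sigma)$ and $\partial_y$ is at most $C\ell(p)^{1/3}$.
\item The function $w=h(\cdot,t)-h(\cdot,s)$ satisfies $\frac12\ell(p)\le w(0)\le2\ell(p)$ and $\sup_{D_{1/4}}w\le C(\ell(p)+\Lambda)$.
\item If $\ell(p)+\Lambda$ is small enough, depending on $n$, then $\ell\le C(\ell(p)+\Lambda)$ on the intrinsic ball of radius $\frac1{10}$ about $p$ in $\Sigma_t$.
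\end{enumerate}
\end{lemma}

\begin{proof}
Let $[s',t]\subset[s,t]$ be the largest interval on which the angle between $\nu(p,\sigma)$ and $\partial_y$ is at most $\frac1{10}$. For $\sigma$ in this interval, the unit graph around $p$ contains a graph $h(\cdot,\sigma)$ over $D_{1/2}$ with the bounds in (i). It is smooth in $\sigma$, and $\partial_\sigma h=v/\la\partial_y,\nu\ra>0$.

Follow a trajectory backwards from $(x,h(x,t))$ until time $\sigma$, and suppose that it stays over $D_{1/2}$. If its height drops by $Y$, then it moves horizontally by at most $Y/3$. Hence
\begin{equation}\label{eq:traj}
|h(x,t)-h(x,\sigma)-Y|\le\tfrac1{12}Y,\qquad \tfrac9{10}Y\le\text{length of the trajectory}\le\tfrac{11}{10}Y .
\end{equation}
In particular $w'=h(\cdot,t)-h(\cdot,s')$ satisfies $w'(0)\le2\ell(p)$. The function $w'$ is nonnegative and bounded in $C^{1,1/2}$, so $|Dw'(0)|\le Cw'(0)^{1/3}$. Since $Dh(0,t)=0$ and $F(p,s')$ is within $\ell(p)$ of the origin, the angle at time $s'$ is at most $C\ell(p)^{1/3}$. For $\delta$ small this is less than $\frac1{20}$, so $s'=s$. The same estimate holds at each intermediate time. This proves (i), and \eqref{eq:traj} gives the first part of (ii).

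Subtracting the equations \eqref{eq:graph} at times $t$ and $s$, we obtain
\begin{equation}\label{eq:lin}
\operatorname{div}(a\,Dw+b\,w)+b'\cdot Dw+d\,w=e,\qquad |e|\le C\Lambda,
\end{equation}
where $a$ is uniformly elliptic and all coefficients are bounded. Since $w\ge0$, the Harnack inequality \cite[Theorems~8.17 and~8.18]{GT} gives $\sup_{D_{1/4}}w\le C(w(0)+\Lambda)$. If this bound is small, then by \eqref{eq:traj} the trajectories through points over $D_{1/8}$ stay over $D_{1/2}$, and their length is at most $2w$. This proves (iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:curv}}

\emph{Step 1 (a lower bound for $\varrho$ bounds the curvature).} Suppose that $\inf\varrho>0$. After scaling the metric, the flow is normalised on $[0,T)$. Given $(p,t)$, choose $s\in[0,t]$ with $\ell(p;s,t)=\delta$ if this is possible, and let $s=0$ otherwise. Take a cut-off function $\zeta$ with $\zeta(0)=1$, supported in the ball of radius $\delta/4$ of the adapted coordinates at $(p,t)$. In the first case $h(0,s)\le-\delta/2$ by Lemma~\ref{lem:disp}, so the graph of $h(\cdot,s)$ does not meet the support of $\zeta$. In both cases Lemma~\ref{lem:EH} gives $|A|(p,t)\le C(1+\max_{\Sigma_0}|A|)$.

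\emph{Step 2 (the blow-up).} Suppose now that $|A|$ is unbounded, so that $\inf\varrho=0$. On compact subintervals of $[0,T)$ the graph radius has a positive lower bound. So we can choose $(p_j,t_j)$ with $\varrho_j=\varrho(p_j,t_j)\to0$ and $\varrho\ge\varrho_j/2$ on $\Sigma\times[0,t_j]$. Multiply the metric by $(2/\varrho_j)^2$. For large $j$ the flow is then normalised on $[0,t_j]$, and
\[
\varrho(p_j,t_j)=2,\qquad 0<H\le\Lambda_j:=\Lambda\varrho_j/2\to0 .
\]
By the uniform $C^{1,1/2}$ bounds and the compactness of immersions \cite{La,Br}, a subsequence of the pointed hypersurfaces $(\Sigma_{t_j},p_j)$ converges locally in $C^1$ to a complete, connected, two-sided immersed hypersurface $(\Gamma,p_\infty)$ of $\R^n$. By \eqref{eq:graph}, $\Gamma$ is weakly minimal, and hence smooth. It is not a hyperplane, since otherwise $\varrho(p_j,t_j)\to\infty$.

In the original metric, $|\Sigma_t|\le e^T|\Sigma_0|$ and $0<H\le\Lambda$. By the monotonicity formula, the area of $\Sigma_t$ in any small ball of radius $\rho$, counted with multiplicity, is at most $C\rho^{n-1}$. So $\Gamma$ has Euclidean volume growth. Since each of its points lies in a graph of fixed size, it is properly immersed.

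\emph{Step 3 (the hypersurface has moved).} Let $\delta_j=\Lambda_j^{1/2}$. Choose $s_j\in[0,t_j]$ with $\ell(p_j;s_j,t_j)=\delta_j$ if this is possible, and let $s_j=0$ otherwise. Put $\ell_j=\ell(\,\cdot\,;s_j,t_j)$. Iterating Lemma~\ref{lem:disp}(iii), we find that for every $R$ and all large $j$,
\begin{equation}\label{eq:chain}
\ell_j\le C_R\,\delta_j\quad\text{on the intrinsic ball of radius $R$ about $p_j$ in }\Sigma_{t_j}.
\end{equation}
So Lemma~\ref{lem:disp} applies near each point of $\Gamma$, and gives graphs $h_j(\cdot,\sigma)$, $\sigma\in[s_j,t_j]$, with $0\le w_j\le C\delta_j$ on $D_{1/4}$. By interpolation, these graphs converge in $C^1(D_{1/4})$, uniformly in $\sigma$, to the function $h_\infty$ that represents $\Gamma$.

If $s_j=0$ for infinitely many $j$, then $h_\infty$ is a limit of dilations of the smooth hypersurface $\Sigma_0$, and hence it is affine. Then $\Gamma$ is a hyperplane, which we have excluded. So $\ell_j(p_j)=\delta_j$ for large $j$.

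\emph{Step 4 (stability).} The functions $w_j/\delta_j$ are bounded on $D_{1/4}$ and solve \eqref{eq:lin} with right-hand side $O(\Lambda_j/\delta_j)\to0$. The coefficients converge uniformly to those of the Euclidean minimal surface operator linearised at $h_\infty$. By the interior H\"older and energy estimates, a subsequence of $w_j/\delta_j$ converges locally uniformly to a solution $w_\infty\ge0$ of the linearised equation. Thus $w_\infty(1+|Dh_\infty|^2)^{-1/2}$ is a Jacobi field on this piece of $\Gamma$.

Along each trajectory the normal converges to the normal of $\Gamma$, so
\[
\ell_j=(1+o(1))\,w_j\,(1+|Dh_\infty|^2)^{-1/2}
\]
locally uniformly. The functions $\ell_j$ do not depend on the chart. Hence a subsequence of $\ell_j/\delta_j$ converges to a function $u\ge0$ on all of $\Gamma$, with
\[
\Delta u+|A|^2u=0,\qquad u(p_\infty)=1 .
\]
By the strong maximum principle $u>0$, and so $\Gamma$ is stable \cite{FS}. This proves (ii).

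\emph{Step 5.} For $3\le n\le7$, every complete, connected, properly immersed, two-sided stable minimal hypersurface of $\R^n$ with Euclidean volume growth is a hyperplane. This is due to Schoen, Simon and Yau \cite{SSY} for $n\le6$, and to Bellettini \cite{Be} for $n=7$. Hence (i) follows from (ii).
\qed

\section{The limit hypersurface and the rate}\label{sec:limit}

In this section $F$ is as in Theorem~\ref{thm:limit}, and $c,C$ are positive constants that may depend on $F$. In particular $|q|\le C$. Since $d\mu_t=e^td\mu_0$, the Laplacian of each $\Sigma_t$ is symmetric with respect to the fixed measure $\mu_0$. We write $|E|=\mu_0(E)$ for $E\subset\Sigma$.

\subsection{Proof of Theorem~\ref{thm:limit}(i)}
If $\varepsilon=1$, then $q\ge n-1$, and \eqref{eq:evol} gives
\[
\frac d{dt}\int H\,d\mu_0\le-(n-1)\int v\,d\mu_0 .
\]
If $\varepsilon\le0$, the field $X=\s(r)\partial_r$ is bounded along the flow by \eqref{eq:ball}, and
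\[
\frac d{dt}\int\la X,\nu\ra\,d\mu=\int v\operatorname{div}X\,d\mu\ge n\int v\,d\mu .
\]
In both cases $\V(0)<\infty$.

Since $|A|$ is bounded, the flow is normalised after a scaling of the metric. If $\ell(p;s,t)\le\delta$, then by Lemma~\ref{lem:disp} the Lipschitz function $w$ is at least $\ell(p)/4$ on a disc of radius $\ell(p)/2$. So $\V(s)\ge c\,\ell(p;s,t)^n$. It follows that $\sup_p\ell(p;s,T)\to0$ as $s\to T$. By Lemma~\ref{lem:disp}(i), both $F(\cdot,t)$ and $\nu(\cdot,t)$ converge uniformly.

The normal exponential map of $\Sigma_{t_0}$ is a local diffeomorphism on $\Sigma\times(-c,c)$, with $c$ independent of $t_0$. Take $t_0$ close to $T$ and pull back the metric. For $t\ge t_0$, the hypersurface $\Sigma_t$ lifts to $\Sigma\times(-c,c)$, and its normal is close to $\partial_y$, where $y$ is the second coordinate. Its projection to $\Sigma$ is a local diffeomorphism homotopic to the identity, and hence a diffeomorphism. So $\Sigma_t$ is the graph of a function $h_t$ on $\Sigma$. The functions $h_t$ increase with $t$ and are bounded in $C^2$. They converge in $C^{1,\alpha}$ to some $h_T\in C^{1,1}$, and the mean curvatures converge weakly by \eqref{eq:graph}.
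\qed

\subsection{The size of the fast region}
We first show that the speed cannot blow up on a small set.

\begin{lemma}\label{lem:conc}
There are $c_0>0$, times $t_j\to T$ and numbers $V_j\to\infty$ such that $|\{v(\cdot,t_j)>V_j\}|\ge c_0$.
\end{lemma}

\begin{proof}
In the graph parametrisation, and in a local chart of $\Sigma$, the equation for $v$ in \eqref{eq:evol} reads
\[
\partial_tv=v^2\big(g^{ik}v_{ik}+b^iv_i+qv\big).
\]
The coefficients are bounded, since $h_t$ is bounded in $C^2$ and $v\le\Lambda v^2$. By \eqref{eq:cont} there are points $(x_*,t_*)$, with $t_*\to T$, at which $v$ takes the value $V=\max_{t\le t_*}v\to\infty$. Use a chart $D_1$, with uniform bounds, centred at $x_*$. On $D_1\times[-1,0]$ define
\[
f(x,s)=V^{-1}v(x,t_*+V^{-2}s)\le1,\qquad z=f-\tfrac12-|x|^2+s .
\]
Then $z(0,0)=\frac12$, and $z\le0$ on the parabolic boundary. Where $z>0$ we have $\frac12<f\le1$, and
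\[
\partial_sz-f^2\big(g^{ik}z_{ik}+b^iz_i\big)\le C .
\]
The operator is uniformly parabolic on this set. The Krylov--Tso maximum principle \cite[Theorem~7.1]{Li} bounds $\sup z$ by a constant times the $L^n$ norm of the right-hand side on $\{z>0\}$. So the space-time measure of $\{f>\frac12\}$ is at least a constant $c$. Hence $|\{v>V/2\}|\ge c_0$ at some time in $[t_*-V^{-2},t_*]$.
\end{proof}

Let $\beta:(0,\infty)\to[0,1]$ be Lipschitz, nondecreasing and zero near $0$, and let $B(\xi)=\int_0^\xi\beta(\eta)\eta^{-2}d\eta$. By \eqref{eq:evol},
\begin{equation}\label{eq:entropy}
\frac d{dt}\int B(v)\,d\mu_0=\int\big(-\beta'(v)|\nabla v|^2+q\,\beta(v)\,v\big)\,d\mu_0 .
\end{equation}

\begin{lemma}\label{lem:fast}
There is $C_1$ such that $|\{H(\cdot,t)<C_1\V(t)\}|\ge c_0/2$ for all $t\in[0,T)$. In particular, $\V(t)\ge c\sqrt{T-t}$.
\end{lemma}

\begin{proof}
Let $a>0$, and let $\beta$ tend to the characteristic function of $(1/a,\infty)$, so that $B(v)\to(a-H)_+$. Integrating \eqref{eq:entropy} from $t$ to $t_j$, we get
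\[
\int(a-H(\cdot,t_j))_+\,d\mu_0\le\int(a-H(\cdot,t))_+\,d\mu_0+C\,\V(t).
\]
As $j\to\infty$, Lemma~\ref{lem:conc} gives $a\,c_0\le a\,|\{H(\cdot,t)<a\}|+C\V(t)$. Choosing $a=2C\V(t)/c_0$ proves the first claim. It implies $-\V'=\int v\,d\mu\ge c/\V$. Since $\V(T)=0$, the second claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:limit}(ii)}
Let $\Ar(h)$ be the area of the graph of $h$. By \eqref{eq:graph}, $\Ar'(h_t)\psi=\int m_t\psi$ for $t\le T$, where $m_t$ is $H$ times a continuous positive factor. So $0\le m_t\le C$. The second derivative $\Ar''(h)$ is a bounded bilinear form on $W^{1,2}(\Sigma)$, which depends continuously on $h\in C^1$. Near $h_T$ it satisfies
\begin{equation}\label{eq:garding}
\Ar''(h)(\psi,\psi)\ge c\|D\psi\|_2^2-C\|\psi\|_2^2 .
\end{equation}
Let $w=h_T-h_t\ge0$ and $a=\|w\|_2$. By Lemma~\ref{lem:fast}, $a\ge c\V(t)\ge c\sqrt{T-t}$. By Taylor's formula,
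\begin{gather}
\int m_tw+\tfrac12Q_t(w,w)=\Ar(h_T)-\Ar(h_t)=(e^T-e^t)|\Sigma_0|\le Ca^2,\label{eq:taylor1}\\
\int(m_T-m_t)\psi=\widetilde Q_t(w,\psi)\qquad\text{for all }\psi\in W^{1,2}(\Sigma).\label{eq:taylor2}
\end{gather}
Here $Q_t$ and $\widetilde Q_t$ are averages of $\Ar''$ along the segment from $h_t$ to $h_T$, and both converge in norm to $\Ar''(h_T)$.

By \eqref{eq:garding} and \eqref{eq:taylor1}, $\|Dw\|_2\le Ca$ and $\int m_tw\le Ca^2$. Then \eqref{eq:taylor2} with $\psi=w$ gives $\int m_Tw\le Ca^2$. Along a sequence $t\to T$, the functions $w/a$ converge weakly in $W^{1,2}$, and strongly in $L^2$, to some $\psi\ge0$ with $\|\psi\|_2=1$. Since $a\to0$, we have $\int m_T\psi=0$. So $\psi$ vanishes almost everywhere outside $Z$, and $|Z|>0$. Testing \eqref{eq:taylor2} with this limit $\psi$, we get
\[
\widetilde Q_t\Big(\frac wa,\psi\Big)=-\frac1a\int m_t\psi\le0,\qquad\text{and hence}\qquad\Ar''(h_T)(\psi,\psi)\le0 .
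\]

Let $\phi=\psi\la\partial_y,\nu\ra$. By the second variation formula, $\Ar''(h_T)(\psi,\psi)$ equals $\int(|\nabla\phi|^2-q\phi^2)\,d\mu$ plus integrals of terms that contain the factor $H\psi$. This formula involves at most two derivatives of $h_T$ and one of $\psi$, so it extends by mollification to $h_T\in C^{1,1}$ and $\psi\in W^{1,2}$. Since $H\psi=0$ almost everywhere, $\phi$ has the required properties.
\qed

\subsection{Proof of Theorem~\ref{thm:limit}(iii)}
The first assertion is in Lemma~\ref{lem:fast}. Suppose that $\Sigma_T$ is not minimal. Then $\int m_t\to\int m_T>0$. Since $H\le\Lambda$, there is $c_1>0$ such that
\begin{equation}\label{eq:slow}
|\{H(\cdot,t)>c_1\}|\ge c_1\qquad\text{for $t$ close to }T .
\end{equation}
We use the self-similar variables $s=-\log(T-t)$ and $f=\sqrt{T-t}\;v$, in which
\[
\partial_sf=f^2(\Delta f+qf)-\tfrac12f .
\]
For $S$ large, let
\[
K=\max_{S\le s\le2S}\frac{\V(t)}{\sqrt{T-t}}=\max_{S\le s\le2S}e^{s/2}\V .
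\]
By Lemma~\ref{lem:fast}, $K\ge c$. We claim that
\begin{equation}\label{eq:claim}
K^2\ge c\log S .
\end{equation}
We may assume that $K\le S^{1/4}$. Below, $\iint$ denotes integration over $\Sigma\times[S,2S]$ with respect to $d\mu_0\,ds$.

\emph{Step 1 (an upper bound).} We have $\int f\,d\mu_0\le-e^{s/2}\,d\V/ds$. Integrating by parts, $\iint f\le K+\frac12KS\le KS$. Let $\lambda\ge1/S$, and let $\beta$ be $0$ on $(0,\lambda]$, affine on $[\lambda,2\lambda]$ and $1$ on $[2\lambda,\infty)$. Then $0\le B\le1/\lambda\le S$. As in \eqref{eq:entropy},
\[
\frac d{ds}\int B(f)\,d\mu_0=\int\Big(-\beta'(f)|\nabla f|^2+q\,\beta(f)f-\frac{\beta(f)}{2f}\Big)\,d\mu_0 .
\]
Integrating over $[S,2S]$, we obtain
\begin{equation}\label{eq:upper}
\frac1\lambda\iint_{\lambda<f<2\lambda}|\nabla f|^2+\frac12\iint_{f\ge2\lambda}\frac1f\le CKS .
\end{equation}

\emph{Step 2 (every level is crossed).} Let $2/S\le\lambda\le S^{-1/2}$ and $s\in[S,2S]$. On the set of Lemma~\ref{lem:fast} we have $f>1/(C_1K)>2\lambda$. On the set in \eqref{eq:slow} we have $f<e^{-S/2}/c_1<\lambda$. Both sets have measure at least $c$. The hypersurfaces $\Sigma_t$ are connected and converge in $C^1$, so they satisfy a uniform $L^1$ Poincar\'e inequality. Applied to $\min\{\max\{f,\lambda\},2\lambda\}$, it gives
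\[
c\lambda\le\int_{\lambda<f<2\lambda}|\nabla f|\,d\mu_0 .
\]
We integrate in $s$, and use the Cauchy--Schwarz inequality and \eqref{eq:upper}:
\[
c^2\lambda^2S^2\le CKS\,\lambda\iint_{\lambda<f<2\lambda}1,\qquad\text{so}\qquad\iint_{\lambda<f<2\lambda}\frac1f\ge\frac{cS}K .
\]

\emph{Step 3 (the logarithm).} Add the last inequality over $\lambda=2^i/S$, $1\le i\le\frac12\log_2S$, and compare with \eqref{eq:upper} for $\lambda=1/S$. This gives
\[
\frac{cS\log S}K\le\iint_{f\ge2/S}\frac1f\le CKS,
\]
which is \eqref{eq:claim}. Since $S\le|\log\tau|\le2S$ on the interval, the first inequality in \eqref{eq:loglog} follows. The second follows from the first, because $\V(t)\le C\int_t^T\max_\Sigma v\,d\sigma$ and, for small $\tau$,
\[
\int_0^\tau\sqrt{\frac{\log|\log\sigma|}{\sigma}}\,d\sigma\le3\sqrt{\tau\log|\log\tau|}.
\]
\qed

\section{Dimensions $n\ge8$}\label{sec:eight}

\subsection{A weight adapted to the Hardt--Simon foliation}
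Write $\R^n=\R^4\times\R^{n-4}$, let $\xi$ and $\eta$ be the norms of the two components of $x$, and let $r=|x|$. Put $G=O(4)\times O(n-4)$, $k=3$ and $l=n-5$. The cone $\mathcal C=\{l\xi^2=k\eta^2\}$ is area-minimising \cite{BDG,Law}, and $|A|^2=(n-2)/r^2$ on it.

We use the following facts, from \cite[Theorems~2.1 and~3.2]{HS}; see also \cite{ES}. The open cone $E=\{l\xi^2<k\eta^2\}$ contains a smooth $G$-invariant minimal hypersurface $\Gamma$ that meets each ray of $E$ once, transversally. We normalise it to contain the orbit $(\xi,\eta)=(0,1)$, and orient it towards the origin. Its blow-downs converge smoothly to $\mathcal C$ away from the origin. Since $\mathcal C$ is strictly minimising and strictly stable, the positive Jacobi field $\chi=-\la x,\nu\ra$ satisfies, at infinity,
\[
\chi=(c+o(1))\,r^{-\gamma_1},\qquad \gamma_1=\gamma-\sqrt{\gamma^2-(n-2)},\qquad \gamma=\frac{n-3}2 .
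\]
Note that $\gamma^2>n-2$ for $n\ge8$, so $\gamma_1<\gamma$.

\begin{lemma}\label{lem:weight}
There is a smooth positive function $\Psi$ on $\R^n\setminus\{0\}$, homogeneous of degree $-\gamma$, such that
\begin{equation}\label{eq:weight}
r^2\Big(|A|^2+\frac{\tr_\Gamma D^2\Psi}\Psi\Big)\le-c<0\qquad\text{on }\Gamma .
\end{equation}
\end{lemma}

\begin{proof}
Let $J=\Delta+|A|^2$ on $\Gamma$. At infinity,
\[
Jr^{-\gamma}=\big(n-2-\gamma^2+o(1)\big)r^{-\gamma-2}<0,\qquad z:=r^{-\gamma}/\chi\to0 .
\]
Choose $a>0$ so small that $Jr^{-\gamma}<0$ on $\{z\le2a\}$. Let $\varphi$ be smooth and concave, with $\varphi(z)=z$ on $[0,a]$, $\varphi'>0$ on $[0,2a)$ and $\varphi'=0$ on $[2a,\infty)$. Then $\psi_0=\chi\,\varphi(z)$ is positive and satisfies
\[
J\psi_0=\varphi'(z)\,Jr^{-\gamma}+\chi\,\varphi''(z)|\nabla z|^2\le0,
\]
with strict inequality on $\{z<2a\}$. Since $\chi>0$, the Dirichlet problem for $J$ is solvable on compact domains. So there is $\psi_1\in C_c^\infty(\Gamma)$ with $J\psi_1=-1$ on the compact set $\{z\ge a\}$. For small $a'>0$, the function $\psi=\psi_0+a'\psi_1$ is positive, satisfies $J\psi<0$, and equals $r^{-\gamma}$ outside a compact set. Hence $r^2J\psi\le-c\psi$.

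Extend $\psi$ to $E$ by homogeneity. The extension equals $r^{-\gamma}$ near $\mathcal C$, and we put $\Psi=r^{-\gamma}$ outside $E$. Since $\Gamma$ is minimal, $\tr_\Gamma D^2\Psi=\Delta\psi$, and \eqref{eq:weight} follows.
\end{proof}

A $G$-invariant hypersurface is generated by a profile curve $(\xi,\eta)=r(\cos\phi,\sin\phi)$. Let $(\cos\theta,\sin\theta)$ be its unit tangent and $\nu=(\sin\theta,-\cos\theta)$. The principal curvatures are $\theta'$, $\sin\theta/\xi$ with multiplicity $k$, and $-\cos\theta/\eta$ with multiplicity $l$. In particular, $|A|\ge1/r$, and
\begin{equation}\label{eq:ode}
r\phi'=\sin(\theta-\phi),\qquad r\theta'=rH-k\,\frac{\sin\theta}{\cos\phi}+l\,\frac{\cos\theta}{\sin\phi}.
\end{equation}
We call $(x/r,\nu,rA)$ the \emph{shape} of a hypersurface at $x$. The left-hand side of \eqref{eq:weight} is a continuous function of the shape, and the shapes of $\Gamma$ form a relatively compact set.

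\begin{lemma}\label{lem:shape}
For every $a>0$ there is $a'>0$ with the following property. Suppose that a profile arc leaves the axis $\{\xi=0\}$ with $\theta=0$, and that $r|H|\le a'$ along it. Then all its shapes are within $a$ of shapes of $\Gamma$.
\end{lemma}

\begin{proof}
The statement is scale invariant, so we may assume that the arc starts at $(0,1)$. Near the axis the equation has the regular integral form
\[
\frac{\sin\theta}\xi=\xi^{-k-1}\int_0^\xi\bar\xi^{\,k}\Big(H+l\,\frac{\cos\theta}\eta\Big)\,d\bar\xi .
\]
By the contraction principle it is uniquely solvable for small $\xi$, with continuous dependence on $H\in C^0$. So, as $a'\to0$, the arc and its principal curvatures converge on bounded intervals of arc length to those of the profile of $\Gamma$.

In the parameter $\int ds/r$, the system \eqref{eq:ode} with $H=0$ is autonomous. The profile of $\Gamma$ converges to the equilibrium $\theta=\phi=\arctan\sqrt{l/k}$, which corresponds to $\mathcal C$. The linearisation there is
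\[
\begin{pmatrix}-1&1\\-(n-2)&-(n-2)\end{pmatrix},
\]
with negative trace and positive determinant. A quadratic Lyapunov function provides arbitrarily small neighbourhoods of the equilibrium that stay invariant when the forcing $rH$ is small enough. For small $a'$ the arc, if it is long enough, enters such a neighbourhood and remains in it.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eight}}
We use conformal coordinates centred at $o$, in which the metric of $\M$ is $(1+\varepsilon r^2/4)^{-2}|dx|^2$. The group $G$ acts by isometries, and $r=|x|$ is comparable to the distance to $o$. Passing from the Euclidean metric to that of $\M$ multiplies $A$ and $H$ by $1+O(r^2)$ and adds $O(r)$. It changes $r^2\overline\nabla^2\Psi/\Psi$ by $O(r^2)$.

\emph{Step 1 (initial data).} Fix a small $r_1>0$. For $0<b\ll r_1$, solve \eqref{eq:ode} with Euclidean mean curvature $1$, starting from $(0,b)$ with $\theta=0$. By the proof of Lemma~\ref{lem:shape}, the curve reaches $r=r_1$, and for $r\gg b$ it is close to the equilibrium. Along a sequence $b\to0$, the curves converge smoothly on $\{0<r\le r_1\}$ to a curve transverse to the circles about the origin.

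Close the limit curve by the arc of $\{r=r_1\}$ that leads to the axis $\{\xi=0\}$. The corner is convex and both pieces are strictly mean convex, so the corner can be rounded off with $H>0$. For small $b$, glue the result to the curve that starts at $(0,b)$, by a cut-off in $\{r_1/4<r<r_1/2\}$. We obtain closed, embedded, $G$-invariant hypersurfaces $\Sigma_0^b$, diffeomorphic to $\Sp^4\times\Sp^{n-5}$. They satisfy $c\le H\le C$, and their curvature is bounded outside any fixed ball about $o$, uniformly in $b$.

Let $\Sigma_t=\Sigma_t^b$ be the maximal solution, which is $G$-invariant. There are $\Lambda$ and $K$, independent of $b$, such that $H\le\Lambda$ for all $t$ and $v\le K\Psi$ at $t=0$. By symmetry, the orbit that starts at $(0,b)$ moves along the axis towards $o$, with speed at least $1/\Lambda$. It is an immersed sphere $\Sp^{n-5}$, so it cannot reach $o$ before time $T$. Hence
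\begin{equation}\label{eq:short}
T\le2\Lambda b .
\end{equation}

\emph{Step 2 (the inner region).} By \eqref{eq:evol} and \eqref{eq:amb}, at a spatial maximum of $v/\Psi$,
\begin{equation}\label{eq:P}
\partial_t\log\frac v\Psi\le v^2P,\qquad P=q+\frac{\tr_\Sigma\overline\nabla^2\Psi-2H\partial_\nu\Psi}\Psi .
\end{equation}
By Lemmas~\ref{lem:weight} and~\ref{lem:shape}, we can fix $r_0<r_1/8$, depending on $\Lambda$ but not on $b$, with the following property. On a $G$-invariant hypersurface with $0<H\le\Lambda$, generated by an arc in $\{r\le2r_0\}$ that leaves the axis with $\theta=0$,
\begin{equation}\label{eq:inner}
P<0,\qquad |A|\le C/r,\qquad \Delta r^2>0 .
\end{equation}
The last inequality only uses $\Delta r^2=2(n-1)+O(\Lambda r)$.

\emph{Step 3 (a bound for the speed).} Cover $\Sigma$ by the fixed sets
\[
\mathcal I=\{p:r(F(p,0))\le r_0\},\qquad \mathcal O=\{p:r(F(p,0))\ge r_0/2\}.
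\]
Let $K_1=4K\max_{r\ge r_0/4}\Psi$. Let $K_2$, independent of $b$, bound $\kappa$ on $\mathcal O$ at $t=0$, and also bound the quantity $C/r$ of \eqref{eq:inner} for $r\ge r_0/4$. Let $[0,t_*)\subset[0,T)$ be the largest interval on which
\[
v\le K_1\quad\text{and}\quad\kappa\le2K_2\qquad\text{on }\mathcal O .
\]
The constants below do not depend on $b$, and we take $b$ small.

By \eqref{eq:short}, the points of $\mathcal O$ move by at most $Cb$ during $[0,t_*)$. In particular $r\ge r_0/4$ on $\mathcal O$. As long as $\mathcal I$ lies in $\{r\le2r_0\}$, it satisfies \eqref{eq:inner}. Then $r$ attains its maximum over $\mathcal I$ on $\partial\mathcal I\subset\mathcal O$, where $r\le r_0+Cb$. By continuity, \eqref{eq:inner} holds on $\mathcal I$ throughout $[0,t_*)$.

Since $\partial\mathcal O\subset\mathcal I$, we have $\kappa\le K_2$ on $\partial\mathcal O$. By \eqref{eq:kappa}, $\LL\kappa\le C$ on $\mathcal O$, and so $\kappa\le K_2+Cb$ there. Moreover $v^2P<0$ on $\mathcal I$ and $v^2P\le C$ on $\mathcal O$. By \eqref{eq:P} and \eqref{eq:short},
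\[
v\le Ke^{Cb}\,\Psi\le2K\Psi\qquad\text{on }\Sigma\times[0,t_*).
\]
These bounds improve strictly on those that define $t_*$. Hence $t_*=T$.

\emph{Step 4 (conclusion).} Fix such a $b$. We have shown that $H\ge c\,r^{\gamma}$ and $|A|\le C/r$ on $\Sigma\times[0,T)$, and $|A|\ge c/r$ holds by symmetry. Since $\Delta r^2>0$ on $\mathcal I$, the function $r$ increases along the profile of $\mathcal I$. So its minimum is attained on the axis, and this minimum decreases with $t$. If it had a positive limit, then both $|A|$ and $v$ would be bounded, contrary to \eqref{eq:cont}. Hence $\operatorname{dist}(o,\Sigma_t)\to0$.
\qed

\section{Solutions without singularities}\label{sec:immortal}

\begin{proof}[Proof of Theorem~\ref{thm:immortal}]
In $\Sp^n$ we have $\LL v\ge(n-1)v^3$, so $T<\infty$ by the maximum principle. Hence $\varepsilon\le0$.

The map $F:\Sigma\times[0,\infty)\to\M$ is a local diffeomorphism. In the pulled-back metric, the time function satisfies $|\nabla t|=H\le\Lambda$, by \eqref{eq:Lambda}. Since $\Sigma$ is compact, a path of finite length in $\Sigma\times[0,\infty)$ stays in a compact set.

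Let $R=\max_{\Sigma_0}r$ and $U=\{r>R\}$. The set $F^{-1}(U)$ does not meet $\Sigma\times\{0\}$. It is nonempty, because the farthest point of $\Sigma_0$ moves outwards. By the previous paragraph, every smooth path in $U$ can be lifted from any preimage of its initial point. So $F:F^{-1}(U)\to U$ is a covering. Since $n\ge3$, $U$ is simply connected, and there is a smooth section $\sigma:U\to F^{-1}(U)$. Let $u=t\circ\sigma$. By \eqref{eq:ball},
\[
u\ge(n-1)\log\frac{\s(r)}{\s(R)},
\]
so $u\to\infty$ as $r\to\infty$.

Let $t>\max_{r=R+1}u$. The set $N_t=\{r>R+1,\ u=t\}$ is a nonempty compact embedded hypersurface. Its image under $\sigma$ is open and closed in $\Sigma\times\{t\}$, and hence equals $\Sigma\times\{t\}$. So $F(\cdot,t)$ is an embedding onto $N_t$.

Outside a compact set, $u$ is therefore a smooth proper solution of $\operatorname{div}(\nabla u/|\nabla u|)=|\nabla u|$ with nonvanishing gradient. So it is a proper weak solution \cite[Lemma~2.3]{HI1}. The level sets of a proper weak solution are Lipschitz radial graphs for all large times. This was proved by Harvie, in \cite{Ha1} for $\R^n$ and in \cite[Theorem~1.1]{Ha3} for $\Hy^n$, by the reflection method of Chow and Gulliver \cite{CG}. A smooth hypersurface that is a Lipschitz radial graph is strictly star-shaped.
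\end{proof}

\end{document}
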